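\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Span}{\operatorname{span}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Constructing the matrices of Horn's problem]
{Constructing the matrices of Horn's problem \\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that computes $b$ binary digits of
real symmetric matrices with prescribed eigenvalues and zero sum,
whenever such matrices exist, in time polynomial in $b$ and the length
of the input. The matrices are read off from one explicit semidefinite
program. The method also applies to positive sums of bounded rank and
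to singular values of products.
\end{abstract}

\maketitle

\section{Introduction}

Horn's problem asks which tuples of real numbers are the spectra of
Hermitian matrices with zero sum. Klyachko \cite{Kl1} and Knutson and
Tao \cite{KT} showed that the answer is given by Horn's inequalities,
and Belkale \cite{Be1} and Knutson, Tao, and Woodward \cite{KTW}
determined which of these are needed. Fulton's survey \cite{Fu1} gives
the history. Friedland \cite{Fr} and Fulton \cite{Fu2} obtained the
inequalities for a positive semidefinite sum, and Buch \cite{Bu},
answering a question of Barvinok, added a bound on the rank. Klyachko
\cite{Kl2} proved that Horn's inequalities also govern the logarithms
of the singular values of matrices whose product is the identity.

These are existence theorems. The hive model of \cite{KT} decides in
polynomial time whether matrices with given spectra and zero sum
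exist, but it does not produce them. Cao and Woerdeman \cite{CW}
approached their construction through real zero polynomials. Franks
\cite{Fra} used operator scaling to give a randomized algorithm that
makes the sum smaller than $\epsilon$. Its running time is polynomial
in $1/\epsilon$, and so exponential in the number of digits. The second
order methods of \cite{AGLOW, BFGOWW} are polynomial in
$\log(1/\epsilon)$. For Horn's problem, however, they start from random
data, and their bounds are exponential in the number of digits of the
eigenvalues.

In this paper we remove both exponential dependencies, as well as the
randomness. Our output is moreover close to an exact solution, which is
a stronger property than nearly satisfying the equations.

Throughout we assume that $m,n\geq2$, and we follow the notation of
\cite{Bu}. A subset $I=\{i_1<\dots<i_t\}$ of $[n]=\{1,\dots,n\}$ defines
a partition $\lambda(I)=(i_t-t,\dots,i_1-1)$ and a Schubert class in
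$H^*\Gr(t,\C^n)$. Let $S^n_t(m)$ be the set of sequences
$(I(1),\dots,I(m))$ for which the product of these classes is non-zero.
We call a sequence $\alpha=(\alpha(1),\dots,\alpha(m))$ of weakly
decreasing $n$-tuples \emph{admissible} if its $mn$ entries add up to
zero and
\begin{equation}\tag{$\triangleright$}
  \sum_{s=1}^m\sum_{i\in I(s)}\alpha_i(s)\geq0
\end{equation}
for all $t<n$ and $(I(1),\dots,I(m))\in S^n_t(m)$. By Klyachko's
theorem, the admissible sequences are exactly the spectra of Hermitian
matrices with zero sum. We write $\|\cdot\|$ for the Frobenius norm.
Our main result is the following.

\begin{thm}\label{T:main}
There is a deterministic algorithm whose input is an admissible
sequence $\alpha$ of rational numbers, written in binary, and an integer
$b\geq1$, and whose output consists of rational symmetric matrices
$\tilde A(1),\dots,\tilde A(m)$ with the following property. There exist
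real symmetric matrices $A(1),\dots,A(m)$ with eigenvalues
$\alpha(1),\dots,\alpha(m)$ such that
\[
  A(1)+\dots+A(m)=0 \qquad\text{and}\qquad
  \|\tilde A(s)-A(s)\|\leq2^{-b}\ \text{ for all } s.
\]
The running time is polynomial in $m$, $n$, $b$, and the binary length
of $\alpha$.

Moreover, real symmetric matrices with eigenvalues $\alpha$ and zero sum
can be chosen as continuous functions of $\alpha$ on the whole cone of
admissible sequences.
\end{thm}

No genericity is assumed. Eigenvalues may be repeated or nearly
repeated, and $\alpha$ may lie on or arbitrarily near the boundary of
the cone.

The algorithm is easy to describe. Let $V\cong\R^n$ be the space of real
polynomials in $z$ of degree less than $n$, with the monomials as an
orthonormal basis. For $1\leq s\leq m$ and $1\leq k\leq n+1$ set
\[
  F_k(s)=\{\,p\in V \mid (z-s)^{k-1}\text{ divides }p\,\}.
\]
We identify symmetric matrices with quadratic forms, denote the
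identity by $\one$, and write $B\preceq B'$ if $B'-B$ is positive
semidefinite. Consider the following conditions on quadratic forms
$P,B(1),\dots,B(m)$ on $V$:
\begin{equation}\tag{$*_\epsilon$}
  \sum_{s=1}^m B(s)=0,\qquad
  B(s)\preceq(\alpha_k(s)+\epsilon)\,P\ \text{ on }F_k(s)
  \quad\text{for all }s\in[m],\ k\in[n].
\end{equation}
These are linear matrix inequalities in the unknowns.

\begin{thm}\label{T:lmi}
Let $\alpha(1),\dots,\alpha(m)$ be weakly decreasing $n$-tuples whose
entries lie in $[-1,1]$ and have total sum zero. Then $\alpha$ is
admissible if and only if, for every $0<\epsilon<1$, the system
$(*_\epsilon)$ has a solution with $P$ positive definite. In this case
it has a solution with
\[
  \one\preceq P\preceq K_\epsilon\one,\qquad
  K_\epsilon=2^{(mn)^c}\epsilon^{-n-1},
\]
where the integer $c$ is an absolute constant.
\end{thm}

The algorithm solves $(*_\epsilon)$ and returns the matrices of the
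forms $B(s)$ in a $P$-orthonormal basis. A similar system treats
products. Here we bound the error in the singular values, and make no
claim about the distance to an exact solution.

\begin{thm}\label{T:prod}
Let $\sigma(1),\dots,\sigma(m)$ be $n$-tuples of positive rational
numbers whose logarithms form an admissible sequence. One can compute,
deterministically and in time polynomial in $m$, $n$, $b$, and the
binary length of $\sigma$, rational matrices with
$G(m)\cdots G(1)=\one$ such that the logarithm of the $k$th singular
value of $G(s)$ is within $2^{-b}$ of $\log\sigma_k(s)$ for all $k$ and
$s$.
\end{thm}

Theorem~\ref{T:main} also gives a constructive answer to Barvinok's
question.

\begin{cor}
Suppose that the rational tuples $\alpha(1),\dots,\alpha(m)$ are the
spectra of Hermitian matrices whose sum is positive semidefinite of
rank at most $r$, that is, they satisfy the inequalities of
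\cite[Thm.~1]{Bu}. Then real symmetric matrices with these properties
can be computed to within $2^{-b}$, deterministically and in time
polynomial in $b$ and the length of the input.
\end{cor}
\begin{proof}
By \cite{KT}, three tuples are the spectra of Hermitian matrices $A$,
$B$, $A+B$ if and only if they form the boundary of a real hive. A hive
is an array of $O(n^2)$ numbers subject to $O(n^2)$ linear inequalities
with coefficients $0,\pm1$. Take as unknowns the spectra of the partial
sums $A(1)+\dots+A(s)$ and a hive for each of the $m-1$ additions.
Require the spectrum $\beta$ of the full sum to be non-negative, with
$\beta_i=0$ for $i>r$. Linear programming finds a rational solution in
polynomial time. Now apply Theorem~\ref{T:main} to the $m+1$ tuples
$\alpha(1),\dots,\alpha(m),(-\beta_n,\dots,-\beta_1)$.
\end{proof}

The idea of fixing general flags and searching for a good inner product
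is Klyachko's \cite{Kl1}. It rests on the work of Kempf and Ness
\cite{KN} and underlies all the scaling algorithms cited above. For
configurations of lines, such an inner product was found by
semidefinite programming in \cite{DKT}. Our main task is to bound its
condition number, uniformly in $\alpha$ and for explicit flags.
Eisenbud and Harris \cite{EH} used the Wronskian to prove that Schubert
varieties for the flags $F(s)$ meet properly. In Section~2 we prove a
quantitative form of this: if the varieties nearly meet, then the
product of their classes is non-zero. In Section~3 we deduce the bound
from a fixed point argument. The map that we use for products is the
one introduced by Kapovich, Leeb, and Millson \cite{KLM}. Section~4
contains the algorithms and the passage to exact solutions.

We write $X\lesssim Y$ if $X\leq2^{(mn)^c}Y$ for an absolute constant
$c$, which may change from line to line. All these constants are
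effective, and we have not tried to make them small.

\section{The flags are sufficiently general}

Let $E_1\supset\dots\supset E_t$ be a complete flag in a complex vector
space $W$ of dimension $t$, with $\dim E_p=t+1-p$. The Schubert variety
for $N=\{p_1<\dots<p_d\}\subset[t]$ consists of the subspaces that have
a basis $v_1,\dots,v_d$ with $v_k\in E_{p_k}$. If
$(N(1),\dots,N(m))\in S^t_d(m)$, then the corresponding Schubert
varieties have a common point for every choice of $m$ flags. For
$I=\{i_1<\dots<i_t\}$ we put $I_N=\{i_p\mid p\in N\}$. We need the
following form of Horn's recursion \cite[Thm.~0.1]{Be2}.

\begin{lemma}[Klyachko, Knutson--Tao, Belkale]\label{L:horn}
Let $I(1),\dots,I(m)$ be subsets of $[n]$ of cardinality $t$. If
$(I(1),\dots,I(m))\notin S^n_t(m)$, then there exist $1\leq d\leq t$ and
$(N(1),\dots,N(m))\in S^t_d(m)$ such that
$\sum_s|\lambda(I(s)_{N(s)})|>d(n-d)$.
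\end{lemma}

The Wronskian of polynomials $u_1,\dots,u_d$ is the determinant
$\Wr(u)$ of the matrix of their derivatives of orders $0,\dots,d-1$. We
write $|p|$ for the Euclidean norm of the coefficients of a polynomial
$p$.

\begin{lemma}\label{L:wr}
If $u_1,\dots,u_d\in V\otimes\C$ are orthonormal, then $\Wr(u)$ has
degree at most $d(n-d)$, and $1\lesssim|\Wr(u)|$.
\end{lemma}
\begin{proof}
Form the $d\times n$ matrix whose $j$th column holds the coefficients
of $z^{j-1}$, and let $p_J$ be its minor with columns
$J=\{j_1<\dots<j_d\}$. The Cauchy--Binet formula gives
$\sum_J|p_J|^2=1$ and
\[
  \Wr(u)=\sum_J p_J\,\Delta(J)\,z^{|\lambda(J)|},\qquad
  \Delta(J)=\prod_{k<l}(j_l-j_k)\in[1,n^{n^2}].
\]
This proves the bound on the degree. We will find a coefficient in
which one term dominates.

Define $L$ by $e^L=2^{n+1}n!\,n^{n^2}$. The function
\[
  \varphi(x)=\max_J\big(\log|p_J|+x\,|\lambda(J)|\big)
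\]
is convex, weakly increasing, and piecewise linear, with fewer than
$n^2$ break points. Hence there is an interval
$[x_0-L,x_0+L]\subset[0,2n^2L]$ on which the maximum is attained by one
fixed set $J_0$. Put $p'_J=p_J\,e^{x_0|\lambda(J)|}$. Up to a common
factor, these are the minors for the polynomials $u_k(e^{x_0}z)$.

If $J$ differs from $J_0$ in exactly one element, then
$|\lambda(J)|\neq|\lambda(J_0)|$. Comparing the two terms at a suitable
end of the interval gives $|p'_J|\leq e^{-L}|p'_{J_0}|$. Row reduce the
coefficient matrix of the polynomials $u_k(e^{x_0}z)$ so that the
columns $J_0$ form the identity. The remaining entries are, up to sign,
the ratios $p'_J/p'_{J_0}$ just estimated, and every ratio
$p'_J/p'_{J_0}$ with $J\neq J_0$ is a minor in these entries. So all
such ratios have absolute value at most $n!\,e^{-L}$.

When $|\lambda(J)|=|\lambda(J_0)|$ we have $p'_J/p'_{J_0}=p_J/p_{J_0}$.
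By the choice of $L$, the coefficient of $z^{|\lambda(J_0)|}$ in
$\Wr(u)$ therefore has absolute value at least $|p_{J_0}|/2$. Finally,
\[
  \log|p_{J_0}|=\varphi(x_0)-x_0|\lambda(J_0)|
  \geq\varphi(0)-2n^4L\geq-n-2n^4L. \qedhere
\]
\end{proof}

\begin{lemma}\label{L:general}
There is a number $0<\delta<1/(2n)$ with $\delta^{-1}\lesssim1$ for
which the following holds. Let $W,W_1,\dots,W_m$ be subspaces of $V$ of
dimension $t$, where $W_s$ has a basis $(x_i)_{i\in I(s)}$ with
$x_i\in F_i(s)$. If every unit vector of every $W_s$ is within distance
$\sqrt n\,\delta$ of $W$, then $(I(1),\dots,I(m))\in S^n_t(m)$.
\end{lemma}
\begin{proof}
Assume that the conclusion fails for some $\delta<1/(2n)$. It is enough
to show that $1\lesssim\delta$. Take $d$ and $N(1),\dots,N(m)$ from
Lemma~\ref{L:horn}, and put $\ell_s=|\lambda(I(s)_{N(s)})|$.

Complexify all spaces. The last $t+1-p$ basis vectors of $W_s$, for
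$1\leq p\leq t$, span a complete flag in $W_s$. The orthogonal
projection $W_s\to W$ is an isomorphism, and carries this to a flag in
$W$. Choose a subspace $W'\subset W$ in the Schubert varieties given by
the sets $N(s)$ and these $m$ flags. Let $u=(u_1,\dots,u_d)$ be an
orthonormal basis of $W'$, and let $u(s)$ be its preimage in $W_s$.
Then $|u_k(s)-u_k|\leq2\sqrt n\,\delta$, so by multilinearity
\[
  |\Wr(u(s))-\Wr(u)|\lesssim\delta .
\]

Write $I(s)_{N(s)}=\{j_1<\dots<j_d\}$. The span of $u(s)$ has a basis
whose $k$th element vanishes to order at least $j_k-1$ at $z=s$. Hence
$\Wr(u(s))$ vanishes there to order at least $\sum_k(j_k-k)=\ell_s$. It
follows that the derivatives of $\Wr(u)$ of order less than $\ell_s$ at
$z=s$ are $\lesssim\delta$ in absolute value.

Since $\sum\ell_s>d(n-d)$, a polynomial of degree at most $d(n-d)$ is
determined by these derivatives. They are obtained from its
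coefficients by an integer matrix with at most $n^2$ columns and with
entries $\lesssim1$. Cramer's rule for an invertible maximal submatrix
gives $|\Wr(u)|\lesssim\delta$. Lemma~\ref{L:wr} now shows that
$1\lesssim\delta$.
\end{proof}

We fix this number $\delta$ for the rest of the paper.

\section{The matrix inequalities are necessary and sufficient}

In this section we prove Theorem~\ref{T:lmi}, starting with
sufficiency. Given $g\in GL(V)$ and $s\in[m]$, choose an orthonormal
basis $q_1,\dots,q_n$ with $gF_k(s)=\Span(q_k,\dots,q_n)$. Let
$\Pi_k(s,g)$ be the orthogonal projection onto $gF_k(s)$, and set
\begin{equation}\label{E:A}
  A(s,g)=\sum_{k=1}^n\alpha_k(s)\,q_kq_k^T
  =\alpha_1(s)\one-\sum_{k=2}^n
   \big(\alpha_{k-1}(s)-\alpha_k(s)\big)\Pi_k(s,g).
\end{equation}
This matrix has eigenvalues $\alpha(s)$. Put $R(g)=\sum_sA(s,g)$.

\begin{lemma}\label{L:close}
Let $\alpha$ be as in Theorem~\ref{T:lmi}, let $0<\epsilon<1$, and let
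$(P,B)$ solve $(*_\epsilon)$ with $P=g^Tg$ for some $g\in GL(V)$. Put
$X(s)=g^{-T}B(s)g^{-1}$. Then
$\|X(s)-A(s,g)\|\lesssim\sqrt\epsilon$ and
$\|R(g)\|\lesssim\sqrt\epsilon$.
\end{lemma}
\begin{proof}
Let $X_{kl}(s)$ be the entries of $X(s)$ in the basis $q_1,\dots,q_n$.
The form $(\alpha_k(s)+\epsilon)\one-X(s)$ is positive semidefinite on
$\Span(q_k,\dots,q_n)$. So the numbers
$D_k(s)=\alpha_k(s)+\epsilon-X_{kk}(s)$ are non-negative. Their sum over
all $k$ and $s$ is $mn\epsilon$, and therefore
$|X_{kk}(s)-\alpha_k(s)|\leq mn\epsilon$. For $k<l$, the restriction of
the same form to $\Span(q_k,q_l)$ gives
\[
  X_{kl}(s)^2\leq D_k(s)\big(\alpha_k(s)-\alpha_l(s)+D_l(s)\big)
  \leq mn\epsilon\,(2+mn\epsilon).
\]
This proves the first estimate. The second follows because
$\sum X(s)=0$.
\end{proof}

If $(*_\epsilon)$ has a solution with $P$ positive definite for every
$\epsilon$, then Lemma~\ref{L:close} and compactness give matrices with
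eigenvalues $\alpha$ and zero sum. Thus $\alpha$ is admissible.

For the converse we treat sums and products together. Suppose we are
given $M\geq3$ and numbers
$M\geq a_1(s)\geq\dots\geq a_n(s)\geq1/M$, and put $a_{n+1}(s)=0$. For a
positive definite form $P$ define
\begin{equation}\label{E:Phi}
  \Phi_s(P)(x)=\sum_{k=1}^n\big(a_k(s)-a_{k+1}(s)\big)
  \min_{y\in F_{k+1}(s)}P(x-y).
\end{equation}
In a $P$-orthonormal basis whose last $n+1-k$ vectors span $F_k(s)$ for
each $k$, the minimum equals $x_1^2+\dots+x_k^2$, and so
$\Phi_s(P)=\sum_ka_k(s)x_k^2$. Thus $\Phi_s$ is continuous and
homogeneous, the matrix $P^{-1}\Phi_s(P)$ has eigenvalues $a(s)$, and
\begin{equation}\label{E:flag}
  \Phi_s(P)\preceq a_k(s)P\ \text{ on }F_k(s).
\end{equation}
The next lemma describes $\Phi_s$ on forms that are nearly degenerate.

\begin{lemma}\label{L:compress}
Let $\pi$ be the orthogonal projection onto a subspace $U\subset V$ of
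dimension $d$, where $0<d<n$. There are subsets $J(1),\dots,J(m)$ of
$[n]$ whose complements form an element of $S^n_{n-d}(m)$, and maps
$\Phi'_s$ from the set of positive definite forms on $U$ to itself,
with the following properties. The eigenvalues of $Q^{-1}\Phi'_s(Q)$ are
the numbers $a_j(s)$ for $j\in J(s)$. If $q,\gamma>0$, $Q\succeq q\one$,
and $P\preceq Q\circ\pi+\gamma\one$, then
\[
  \Phi_s(P)\preceq\big(1+2M^2\delta^{-2n}\gamma/q\big)\,
  \Phi'_s(Q)\circ\pi+2M\gamma\one .
\]
\end{lemma}
\begin{proof}
Fix $s$, and let $e_1,\dots,e_n$ be an orthonormal basis with
$F_k(s)=\Span(e_k,\dots,e_n)$. We define $J=J(s)$ by considering
$k=n,n-1,\dots,1$ in turn. Put $k$ in $J$ if the distance from $\pi e_k$
to $\Span(\pi e_j\mid j\in J,\,j>k)$ exceeds $\delta$.

The vectors $\pi e_j$ for $j\in J$ are independent. They also span $U$,
since a unit vector of $U$ orthogonal to all of them would have every
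coordinate at most $\delta$ in absolute value. So $\pi$ maps
$Y=\Span(e_j\mid j\in J)$ isomorphically onto $U$. The singular values
of this map are at most one and their product exceeds $\delta^d$. Hence
$|y|\leq\delta^{-n}|\pi y|$ for $y\in Y$.

For $i\notin J$ there is a vector
$x_i\in e_i+\Span(e_j\mid j\in J,\,j>i)\subset F_i(s)$ with
$|\pi x_i|\leq\delta$. If $x=\sum c_ix_i$, then $c_i$ is the
$e_i$-coordinate of $x$, so $|\pi x|\leq\sqrt n\,\delta|x|$.
Lemma~\ref{L:general}, applied to $W=U^\perp$ and $W_s=\Span(x_i)$,
proves the assertion about the complements of the sets $J(s)$.

Define $\Phi'_s(Q)$ by \eqref{E:Phi}, with $\pi(Y\cap F_{k+1}(s))$ in
place of $F_{k+1}(s)$. An adapted $Q$-orthonormal basis shows that it
has the stated eigenvalues. Given $x\in V$ and $k$, choose
$y\in Y\cap F_{k+1}(s)$ to minimize $Q(\pi x-\pi y)$. Then $\pi y$ is a
$Q$-orthogonal projection of $\pi x$, so
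$|y|^2\leq\delta^{-2n}Q(\pi y)/q\leq\delta^{-2n}Q(\pi x)/q$. Therefore
\[
  P(x-y)\leq Q(\pi x-\pi y)+2\gamma|x|^2
  +2\delta^{-2n}(\gamma/q)\,Q(\pi x).
\]
Multiply by $a_k(s)-a_{k+1}(s)$ and sum over $k$. The weights add up to
$a_1(s)\leq M$, and $Q\preceq M\Phi'_s(Q)$, so the estimate follows.
\end{proof}

We use the maps $\Phi_s$ in two cases. In the \emph{additive case},
$\alpha$ is admissible with entries in $[-1,1]$, and we set
\[
  a_k(s)=\alpha_k(s)+2,\qquad M=3,\qquad
  \Psi=\frac1{2m}(\Phi_1+\dots+\Phi_m).
\]
In the \emph{multiplicative case}, the numbers $\log a_k(s)$ form an
admissible sequence, and we set $\Psi=\Phi_m\circ\dots\circ\Phi_1$. We
have $\tr(P^{-1}\Psi(P))=n$ in the first case and
$\det(P^{-1}\Psi(P))=1$ in the second. In both cases it follows that
$\Psi(P)-P$ is never positive definite. We also have
$\Psi(P)\preceq M^mP$. Subtracting $(\triangleright)$ from the total
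sum, we see that the sets of Lemma~\ref{L:compress} satisfy
\begin{equation}\label{E:J}
  \sum_{s=1}^m\sum_{j\in J(s)}a_j(s)\leq2md,
  \qquad\text{respectively}\qquad
  \prod_{s=1}^m\prod_{j\in J(s)}a_j(s)\leq1 .
\end{equation}

\begin{lemma}\label{L:fixed}
In both cases, for every $0<\epsilon<1$ there is a form $P$ with
$\Psi(P)\preceq(1+\epsilon)P$ and $\one\preceq P\preceq K\one$, where
$K\lesssim M^{3mn}\epsilon^{-n-1}$.
\end{lemma}
\begin{proof}
Set
\[
  \theta=\frac{\epsilon}{4m+4},\qquad
  \Gamma=\frac{(2M^2)^m\delta^{-2n}}{\theta},\qquad
  \eta=\frac{\epsilon}{n\Gamma^n},\qquad K=\frac{2M^m}{\eta}.
\]
The map $P\mapsto(\Psi(P)+\eta\one)/\tr(\Psi(P)+\eta\one)$ preserves the
non-empty compact convex set of forms with $\tr P=1$ and
$P\succeq K^{-1}\one$. By Brouwer's theorem this set contains a form
$P$ with
\[
  \Psi(P)+\eta\one=\rho P
\]
for some $\rho>0$. If $\rho\leq1+\epsilon$, then $KP$ has the required
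properties. We assume that $\rho>1+\epsilon$ and derive a contradiction.

Let $p_1\geq\dots\geq p_n$ be the eigenvalues of $P$. If
$p_n\geq\eta/\epsilon$, then $\Psi(P)\succeq(\rho-\epsilon)P$, which is
impossible. So $p_n<\Gamma^{-n}/n$, while $p_1\geq1/n$. Hence there is a
smallest index $d<n$ with $p_{d+1}<p_d/\Gamma$, and it satisfies
$p_d\geq\Gamma^{1-d}/n\geq\Gamma\eta$. Divide $P$ and $\eta$ by $p_d$.
Let $U$ be spanned by eigenvectors for the $d$ largest eigenvalues, and
let $Q=P|_U$. We then have
\[
  Q\succeq\one,\qquad P\preceq Q\circ\pi+\Gamma^{-1}\one,\qquad
  \eta\leq\Gamma^{-1}\leq\theta,
\]
and in particular $(\rho-\theta)Q\preceq\Psi(P)|_U$.

In the additive case, Lemma~\ref{L:compress} gives
\[
  \Phi_s(P)|_U\preceq(1+\theta)\Phi'_s(Q)+\theta\one
  \preceq(1+\theta)^2\Phi'_s(Q).
\]
Sum over $s$, take traces relative to $Q$, and use \eqref{E:J}. We obtain
$\rho-\theta\leq(1+\theta)^2$.

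In the multiplicative case, put $Q_0=Q$ and
$Q_s=(1+\theta)\Phi'_s(Q_{s-1})$, so that $Q_s\succeq M^{-s}\one$. By the
choice of $\Gamma$, Lemma~\ref{L:compress} and induction on $s$ give
\[
  \Phi_s\circ\dots\circ\Phi_1(P)\preceq
  Q_s\circ\pi+(2M)^s\Gamma^{-1}\one .
\]
For $s=m$ this implies $(\rho-\theta)Q\preceq(1+\theta)Q_m$. By
\eqref{E:J} we have $\det(Q^{-1}Q_m)\leq(1+\theta)^{md}$, and so
$\rho-\theta\leq(1+\theta)^{m+1}$.

In either case $\rho\leq\theta+e^{\epsilon/4}<1+\epsilon$, a
contradiction.
\end{proof}

We can now complete the proof of Theorem~\ref{T:lmi}. Let $\alpha$ be
admissible, and take $P$ from the additive case of Lemma~\ref{L:fixed},
with $\epsilon/(2n)$ in place of $\epsilon$. The eigenvalues of
$P^{-1}(\Psi(P)-P)$ are at most $\epsilon/(2n)$ and add up to zero, so
they are at least $-\epsilon/2$. The forms
\[
  B(s)=\Phi_s(P)-2\Psi(P)
\]
have zero sum and satisfy $B(s)\preceq\Phi_s(P)-2P+\epsilon P$. By
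\eqref{E:flag} they solve $(*_\epsilon)$, and Lemma~\ref{L:fixed} gives
the bound on $P$.

\section{Construction of the matrices}

We first show that a solution of $(*_\epsilon)$ is close to an exact
solution of Horn's problem. In the next two lemmas $\alpha$ is
admissible with entries in $[-1,1]$. The first is a quantitative form
of the convexity used in \cite{KN}.

\begin{lemma}\label{L:monotone}
If $H$ is symmetric and $g'=e^Hg$, then
\[
  \sum_{s=1}^m\|A(s,g')-A(s,g)\|^2\leq4\tr\big(H(R(g)-R(g'))\big).
\]
\end{lemma}
\begin{proof}
Let $\Pi$ and $\Pi'$ be the orthogonal projections onto a subspace $F$
and onto $e^HF$. Let $w$ be a unit vector in the top exterior power of
$F$, and put $w'=e^Hw/|e^Hw|$. The derivation of the exterior algebra
induced by $H$ is self-adjoint, and its expectation at $w$ is
$\tr(H\Pi)$. Jensen's inequality gives
\[
  \langle w,e^Hw\rangle\geq e^{\tr(H\Pi)},\qquad
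  \langle w',e^{-H}w'\rangle\geq e^{-\tr(H\Pi')}.
\]
The product of the left hand sides is $\langle w,w'\rangle^2$. If
$\phi_i$ are the principal angles between the two subspaces, then
\[
  \langle w,w'\rangle^2=\prod_i\cos^2\phi_i
  \leq e^{-\sum_i\sin^2\phi_i}=e^{-\|\Pi'-\Pi\|^2/2}.
\]
Hence $\|\Pi'-\Pi\|^2\leq2\tr(H(\Pi'-\Pi))$. The coefficients
$\alpha_{k-1}(s)-\alpha_k(s)$ in \eqref{E:A} are non-negative with sum at
most $2$. The Cauchy--Schwarz inequality therefore gives
\[
  \|A(s,g')-A(s,g)\|^2\leq4\tr\big(H(A(s,g)-A(s,g'))\big),
\]
and we sum over $s$.
\end{proof}

For $0<\epsilon<1$, let $\mathcal K(\alpha,\epsilon)$ be the convex set
of solutions of $(*_\epsilon)$ with
$\one\preceq P\preceq3K_{\epsilon/2}\one$. Take the solution of
$(*_{\epsilon/2})$ provided by Theorem~\ref{T:lmi} and multiply it by
$2$. This gives a point of $\mathcal K(\alpha,\epsilon)$ at which every
defining inequality holds with a margin of at least $\epsilon\one$. We
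call any point with this margin a \emph{strict} point.

\begin{lemma}\label{L:exact}
Let $(P,B)\in\mathcal K(\alpha,\epsilon)$ and $P=g^Tg$. There are real
symmetric matrices $A(s)$ with eigenvalues $\alpha(s)$ and zero sum such
that $\|g^{-T}B(s)g^{-1}-A(s)\|\lesssim\epsilon^{1/6}$.
\end{lemma}
\begin{proof}
Put $\epsilon_j=2^{-j}\epsilon$ and choose points
$(P_j,B_j)\in\mathcal K(\alpha,\epsilon_j)$, with $(P_0,B_0)=(P,B)$.
Starting from $g_0=g$, define
\[
  H_j=\tfrac12\log\big(g_j^{-T}P_{j+1}g_j^{-1}\big),\qquad
  g_{j+1}=e^{H_j}g_j .
\]
Then $g_j^Tg_j=P_j$ for all $j$. The bounds on $P_j$ and $P_{j+1}$ give
$\|H_j\|\lesssim\log(2/\epsilon_j)$, and Lemma~\ref{L:close} gives
$\|R(g_j)\|\lesssim\sqrt{\epsilon_j}$. By Lemma~\ref{L:monotone},
\[
  \|A(s,g_{j+1})-A(s,g_j)\|^2
  \lesssim\sqrt{\epsilon_j}\,\log(2/\epsilon_j)\lesssim\epsilon_j^{1/3},
\]
with constants independent of $j$ and $\alpha$. So $A(s,g_j)$ converges
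to a matrix $A(s)$ with eigenvalues $\alpha(s)$, and
$\|A(s)-A(s,g)\|\lesssim\epsilon^{1/6}$. The limits add up to zero
because $R(g_j)\to0$. The stated estimate now follows from
Lemma~\ref{L:close}.
\end{proof}

The same construction proves the continuity statement of
Theorem~\ref{T:main}. Consider the compact set of admissible $\alpha$
with entries in $[-1,1]$, and take $\epsilon=1/2$. A strict point of
$\mathcal K(\alpha,\epsilon_j)$ lies in $\mathcal K(\alpha',\epsilon_j)$
for all $\alpha'$ near $\alpha$. Since these sets are convex, a
partition of unity lets us choose $(P_j,B_j)$ continuously in $\alpha$.
With $g_0=P_0^{1/2}$, each $A(s,g_j)$ is then continuous in $\alpha$.
The convergence is uniform, so the limits are continuous. We restrict
them to the sequences with $\max|\alpha_k(s)|=1$ and extend to the cone
by homogeneity.

For the algorithms we use the ellipsoid method \cite[Thm.~3.2.1]{GLS}
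in the following form. Suppose that a set defined by linear matrix
inequalities with rational coefficients lies in the ball of radius
$2^\ell$ about the origin and contains some ball of radius $2^{-\ell}$.
Then a rational point of the set can be found deterministically, in
time polynomial in $\ell$ and the binary length of the inequalities.
The separation oracle is symmetric Gaussian elimination, which either
verifies that a rational matrix is positive semidefinite or finds a
rational vector on which the form is negative.

We now prove the first statement of Theorem~\ref{T:main}. After dividing
$\alpha$ by a power of two and increasing $b$ accordingly, we may assume
that its entries lie in $[-1,1]$. Let $\epsilon=2^{-h}$, where $h$ is
chosen below. We use $P,B(1),\dots,B(m-1)$ as coordinates on
$\mathcal K(\alpha,\epsilon)$, and write forms on $F_k(s)$ in the
integral basis $(z-s)^j$, $k-1\leq j<n$. A strict point is the center
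of a ball of radius $\epsilon/(m+2)$ contained in the set. By
Lemma~\ref{L:close}, the set lies in a ball of radius
$\lesssim K_{\epsilon/2}$. We can therefore find a rational point
$(P,B)$ in time polynomial in $m$, $n$, $h$, and the length of $\alpha$.

Compute a factorization $P=T^TDT$, with $T$ rational and unitriangular
and $D$ rational and diagonal. Let $\tilde D$ be a rational diagonal
matrix whose entries approximate those of $D^{1/2}$ with relative error
at most $\epsilon$. Put $g=D^{1/2}T$ and $\tilde g=\tilde DT$, and return
\[
  \tilde A(s)=\tilde g^{-T}B(s)\,\tilde g^{-1}.
\]
The matrix $g^{-T}B(s)g^{-1}$ has norm $\lesssim1$, so $\tilde A(s)$
differs from it by $\lesssim\epsilon$. Lemma~\ref{L:exact} gives an
exact solution with $\|\tilde A(s)-A(s)\|\leq2^{(mn)^c}\epsilon^{1/6}$
for an absolute constant $c$. Taking $h=6(b+(mn)^c)$ completes the proof
of Theorem~\ref{T:main}.

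It remains to prove Theorem~\ref{T:prod}. Put $a_k(s)=\sigma_k(s)^2$,
let $M\geq3$ be the least integer for which all these numbers lie in
$[1/M,M]$, and let $\epsilon=2^{-b}/(10mn)$. Take $P$ and $K$ from the
multiplicative case of Lemma~\ref{L:fixed}, with $\epsilon/(4n)$ in
place of $\epsilon$. Consider the linear matrix inequalities
\begin{equation}\label{E:prod}
  P_s\preceq(1+\epsilon)\,a_k(s)\,P_{s-1}\ \text{ on }F_k(s),\qquad
  \one\preceq P_s\preceq3M^{2m}K\one
\end{equation}
for $s\in[m]$ and $k\in[n]$, in unknown forms $P_0,\dots,P_{m-1}$, where
$P_m=P_0$.

Since $\det(P^{-1}\Psi(P))=1$ and
$\Psi(P)\preceq(1+\epsilon/(4n))P$, we have
$P\preceq(1+\epsilon/2)\Psi(P)$. Set $P_0=2M^mP$ and
$P_s=\Phi_s(P_{s-1})$ for $0<s<m$. By \eqref{E:flag}, these forms satisfy
all of \eqref{E:prod} with a margin of at least $(\epsilon/M)\one$. The
solution set therefore contains a ball of radius $\epsilon/(3M^2)$, and
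the ellipsoid method finds a rational solution in polynomial time.

For any solution, the Courant--Fischer theorem shows that the $k$th
largest eigenvalue of $P_{s-1}^{-1}P_s$ is at most
$(1+\epsilon)a_k(s)$. The product of all $mn$ eigenvalues is one, as is
the product of all the $a_k(s)$. Hence the same eigenvalue is at least
$(1+\epsilon)^{-mn}a_k(s)$. As above, compute rational matrices $g_s$,
with $g_m=g_0$, such that
$e^{-\epsilon}P_s\preceq g_s^Tg_s\preceq e^{\epsilon}P_s$, and return
$G(s)=g_sg_{s-1}^{-1}$. Then $G(m)\cdots G(1)=\one$. The squared singular
values of $G(s)$ are the eigenvalues of
$(g_{s-1}^Tg_{s-1})^{-1}g_s^Tg_s$, and their logarithms are within
$(mn+2)\epsilon\leq2^{-b}$ of the numbers $\log a_k(s)$. This proves
Theorem~\ref{T:prod}.

\end{document}
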